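\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\RT}{RT}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}

\title[The Muskat problem at critical regularity]{Well-posedness and ill-posedness of the Muskat problem with a viscosity jump at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interface between two fluids of different viscosities in a porous medium of any dimension. A Lipschitz graph that has bounded initial velocity and is uniformly Rayleigh--Taylor stable launches a global smooth solution if its Zygmund seminorm is small, and a local one if this seminorm is small at small scales. In particular, a small initial velocity in $L^\infty$ suffices for global existence. Smallness of the interface alone does not suffice. We construct $C_c^\infty$ graphs, arbitrarily small in $C^1$ and in the critical Sobolev space, that violate the Rayleigh--Taylor condition and launch no $C^{1,\alpha}$ solution. Finally, for interfaces of dimension at least two, we show that arbitrarily small stable graphs can become unstable in finite time.
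\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}
We consider the two-phase Muskat problem in $\R^n$, $n=d+1\ge2$. Write $X=(x,y)\in\R^d\times\R$, $\Gamma(t)=\{y=h(x,t)\}$, $\Omega^\pm(t)=\{\pm(y-h)>0\}$ and $\nu=(-\nabla h,1)$. The equations are
\begin{subequations}\label{muskat}
\begin{alignat}{2}
\mu^\pm u^\pm+\nabla p^\pm=-\rho^\pm e_n,\quad \dv u^\pm&=0&\qquad&\text{in }\Omega^\pm(t),\\
p^+=p^-,\qquad u^+\cdot\nu=u^-\cdot\nu&=h_t&&\text{on }\Gamma(t),
\end{alignat}
\end{subequations}
with $u(t)\in L^2(\R^n)$, viscosities $\mu^\pm>0$ and densities $\rho^->\rho^+$. After changing units and adding a linear function to the pressure, we may assume
\[
\mu^++\mu^-=1,\qquad \rho^+=0,\qquad \rho^-=1,
\]
and we set $A_\mu=\mu^--\mu^+$. The interface determines $u$, so \eqref{muskat} is an equation $h_t=N(h)$ with $N(h)=u\cdot\nu$. It is invariant under $h\mapsto r^{-1}h(rx,rt)$. Hence $C^1$, $W^{1,\infty}$, $H^{1+d/2}$ and $B^{1+d/p}_{p,q}$ are critical spaces.

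\subsection{The Rayleigh--Taylor stability condition}
The problem is parabolic where
\begin{equation}\label{RT}
\RT[h]:=(\nabla p^+-\nabla p^-)\cdot\nu=1+A_\mu N(h)>0 .
\end{equation}
If $A_\mu=0$, every graph is stable. If $A_\mu\ne0$, then \eqref{RT} is a nonlocal condition on $h$. Matioc \& Prokert \cite{MP} record as an open question whether every graph satisfies it.

\subsection{Prior results on the Muskat problem}
For equal viscosities, the critical theory is well developed. Cameron \cite{Ca} proved global regularity for slopes less than one, and C\'ordoba \& Lazar \cite{CL} for Lipschitz data small in $\dot H^{3/2}$. Alazard \& Q.-H.~Nguyen \cite{AN} treated $H^{3/2}(\R)$ data, and Chen, Q.-H.~Nguyen \& Xu \cite{CNX} treated $C^1$ data. Castro, C\'ordoba, Fefferman, Gancedo \& L\'opez-Fern\'andez \cite{CCFGL} showed that steep graphs can lose stability by turning over. For the one-phase problem, Alazard \& Koch \cite{AK} obtained global regularity for large subcritical data.

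For different viscosities, C\'ordoba, C\'ordoba \& Gancedo \cite{CCG} proved local existence for stable $H^3$ data. Cheng, Granero-Belinch\'on \& Shkoller \cite[Theorem 2.1]{CGS} proved local well-posedness for $H^2(\R)$ data small in $H^{3/2+s}$, $s>0$. H.~Q.~Nguyen \& Pausader \cite{NP} covered all stable data in $H^s(\R^d)$, $s>1+d/2$; see also \cite{MP}.

We know of three results at critical regularity. Gancedo, Garc\'ia-Ju\'arez, Patel \& Strain \cite{GGPS} obtained global solutions for slopes of medium size in the Wiener algebra. H.~Q.~Nguyen \cite{Ng} obtained them for small data in $\dot B^1_{\infty,1}(\R^d)$. Abels, Matioc \& Walker \cite{AMW} proved local well-posedness for large stable data in $B^{1+1/p}_{p,1}(\R)$. All three require the dyadic pieces of $\nabla h_0$ to be summable in $L^\infty$.

\subsection{Well-posedness without summability over scales}
When $A_\mu\neq0$, each scale of the interface multiplies the local flow by a matrix close to the identity, and summability makes the product converge. For our positive result we do not estimate this product. We compare the velocity at time $t$ directly with the initial velocity at distance $t$ from the interface. For the negative results we let the factors accumulate.

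Several tools are borrowed. The semi-ALE velocity is that of \cite{CGS}. Alinhac's good unknown was used for this problem in \cite{NP}, and frozen coefficients with time-weighted norms in \cite{CNX}. Our Rellich identity is of the type in \cite{EFV}. Ill-posedness in the unstable regime is classical, see \cite{SCH}; the new point is that small graphs reach this regime. Solving forward and backward in time from a marginally stable analytic interface is the strategy of \cite{CCFGL}.

\section{Statement of the main theorems}
A \emph{solution} on $[0,T)$ is a continuous function $h\in L^2_{loc}([0,T);H^{1/2}(\R^d))$, with $\nabla h$ bounded, such that $h_t=N(h)$ in distributions. We fix an exponent $\alpha=\alpha(d,\mu^\pm)\in(0,1/4)$ in Section \ref{sec3}, and set
\[
\|h\|_T=\operatorname*{ess\,sup}_{0<t<T}\ t^\alpha\big([\nabla h(t)]_\alpha+[h_t(t)]_\alpha\big).
\]
We write $u_0$ for the velocity determined by $h_0$. For Lipschitz $h_0$, inequalities for $\RT[h_0]$ are meant in distributions.

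\begin{theorem}[Global and local well-posedness]\label{thm1}
Let $d\ge1$ and $\mu^\pm,K,\lambda>0$. There are positive constants $\varepsilon,c_*,\delta,C$, depending only on these parameters, with the following property. Let $R\in(0,\infty]$, and let $h_0\in H^{1/2}(\R^d)$ be Lipschitz with
\begin{gather}
\|\nabla h_0\|_\infty+\|u_0\|_\infty\le K,\qquad \RT[h_0]\ge\lambda,\label{H1}\\
|h_0(x+z)+h_0(x-z)-2h_0(x)|\le\varepsilon|z|\qquad(x\in\R^d,\ |z|<R).\label{H2}
\end{gather}
Then there is a solution with datum $h_0$ on $[0,T)$, $T=c_*R$, satisfying
\[
\|\nabla h\|_\infty+\|u\|_\infty\le C,\qquad \RT\ge\lambda/2,\qquad \|h\|_T\le\delta .
\]
It is the only solution with this datum that satisfies the last bound, on $[0,T)$ or on any shorter interval. Moreover, $h(t)\in C^\infty(\R^d)$ for $t>0$, and
\[
\|h(t)\|_{L^2}^2+2\int_0^t\!\!\int_{\R^n}\mu|u|^2=\|h_0\|_{L^2}^2 .
\]
In particular, the solution is global if $R=\infty$.
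\end{theorem}

The slope and the velocity may be large. Condition \eqref{H2} holds for some $R>0$ whenever $\nabla h_0$ is uniformly continuous or $h_0\in H^{1+d/2}$.

\begin{corollary}[Small initial velocity]\label{cor}
There is $\varepsilon_0(d,\mu^\pm)>0$ such that every Lipschitz $h_0\in H^{1/2}(\R^d)$ with $\|u_0\|_\infty\le\varepsilon_0$ launches a global solution, smooth for $t>0$.
\end{corollary}

\begin{remark}
Data that are small in $H^{3/2+s}(\R)$ have small velocity. So the infinitely-deep solutions of \cite[Theorem 2.1]{CGS} extend globally, and the $H^2$ assumption can be dropped. Among data in $H^{1/2}$, Theorem \ref{thm1} covers those of \cite{Ng,AMW}, and in every dimension it covers large stable data in $B^1_{\infty,1}$ (Remark \ref{besov}). It also gives global solutions for some data that are neither in $C^1$ nor in $H^{1+d/2}$ (Remark \ref{example}).
\end{remark}

One would like to replace \eqref{H1} by smallness of $h_0$ in $H^{1+d/2}$ or in $C^1$, as is possible for equal viscosities when $d=1$. This is false. Below, $K_0$ depends only on $d$ and $\mu^\pm$.

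\begin{theorem}[Ill-posedness for small critical data]\label{thm2}
Let $d\ge1$ and $\mu^+\ne\mu^-$. For every $q>1$ and $\eta>0$ there is $h_0\in C_c^\infty(\R^d)$ with
\[
\|h_0\|_{C^1}+\|h_0\|_{B^{1+d}_{1,q}}<\eta,\qquad\|u_0\|_\infty\le K_0,\qquad \RT[h_0](0)<0,
\]
which is not the datum of any solution in $L^\infty(0,T;H^{1/2}\cap C^{1,\alpha'})$, for any $T>0$ and $\alpha'>0$.
\end{theorem}

The space $B^{1+d}_{1,q}$ embeds in $B^{1+d/p}_{p,q}$ for all $p\ge1$, and in $H^{1+d/2}$ when $q\le2$. Thus \cite[Theorem 2.1]{CGS} fails at $s=0$, and the third index in \cite{Ng} cannot be increased. The question in \cite{MP} has a negative answer for every nonzero viscosity jump.

For $d\ge2$, it is not even enough to assume that the small datum is stable.

\begin{theorem}[Rayleigh--Taylor breakdown for small data]\label{thm3}
Let $d\ge2$ and $\mu^+\ne\mu^-$. For every $\eta>0$ there is a solution on an interval $[0,T]$, real-analytic in $x$, such that
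\[
\sup_t\big(\|h(t)\|_{C^1}+\|h(t)\|_{H^{1+d/2}}\big)<\eta,\qquad\sup_t\|u(t)\|_\infty\le K_0,
\]
and $\inf\RT[h(0)]>0>\inf\RT[h(T)]$. Hence $\varepsilon$ in Theorem \ref{thm1} must depend on $\lambda$.
\end{theorem}

\begin{remark}
We do not know whether Theorem \ref{thm3} holds for $d=1$, or whether the bound on $u_0$ in \eqref{H1} can be removed. Because of that bound, Theorem \ref{thm1} does not contain the equal-viscosity results cited above, and it does not recover the explicit constants of \cite{GGPS}. Theorem \ref{thm2} does not exclude solutions rougher than $C^{1,\alpha'}$. Confined geometries are not treated.
\end{remark}

\subsection{Notation}
We write $v=(v',v_n)$ for vectors, $\sigma=1/\mu$ and $\Lambda=|D_x|$. The operators $\Delta_k$, $k\in\mathbb Z$, are Littlewood--Paley projections in $x$ with radial symbols. We denote the H\"older seminorm by $[\,\cdot\,]_\alpha$; for functions on $\R^n$, it is taken separately in $\{y>0\}$ and in $\{y<0\}$. For bounded $f$ on $\R^d$, $[f]_\alpha\simeq\sup_k2^{k\alpha}\|\Delta_kf\|_\infty$. We set
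\[
\E=H^{1/2}\cap C^{1,\alpha}(\R^d),\qquad |g|_r=r^\alpha[\nabla g]_\alpha+r^{\alpha-1}[g]_\alpha .
\]
By interpolation, $\|\nabla g\|_\infty\le C|g|_r$.

\section{The semi-ALE formulation}\label{sec3}
Let $\gamma$ be the exponent in Proposition \ref{DG}, and fix an irrational $\alpha\in(0,\gamma/2]$. This section is valid for any such $\alpha$.

\subsection{The equations on a fixed domain}
Let $\psi(x,y)=(x,y+h(x))$, and define
\[
U=u\circ\psi,\quad \phi=(p+\rho y)\circ\psi,\quad w=(U',U_n-\nabla h\cdot U'),\quad S=(\nabla h,\nabla\phi).
\]
Then $\nabla\phi=-\mu(U'+U_n\nabla h,U_n)$, so $S$ and $(\nabla h,U)$ are polynomial functions of each other. The stationary part of \eqref{muskat} becomes
\begin{equation}\label{ALE}
\begin{gathered}
w=W(S):=-\sigma\A(\nabla h)\nabla\phi,\qquad \A(\xi)=\begin{pmatrix}\mathrm{Id}&-\xi\\-\xi^T&1+|\xi|^2\end{pmatrix},\\
\dv w=0\ \text{ in }\R^n,\qquad \phi^--\phi^+=h,\quad N(h)=w_n\ \text{ on }\{y=0\}.
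\end{gathered}
\end{equation}
Since the jump of $\nabla p$ is parallel to $\nu$,
\begin{equation}\label{a}
a:=1+\phi^+_y-\phi^-_y=\RT[h]/(1+|\nabla h|^2)\quad\text{on }\{y=0\}.
\end{equation}

For Lipschitz $h\in H^{1/2}$, we subtract $\mathbf 1_{y<0}e^{y\Lambda}h$ from $\phi$ and solve \eqref{ALE} by the Lax--Milgram theorem. With constants depending on $\|\nabla h\|_\infty$,
\begin{equation}\label{energy}
\|N(h)\|_{H^{-1/2}}\lesssim\|u\|_{L^2}\simeq\|h\|_{\dot H^{1/2}},\qquad \int\mu|u|^2=-\langle N(h),h\rangle .
\end{equation}
For $h\in\E$, Proposition \ref{Sch} shows that the solution operator $F\mapsto\nabla f$ of $\dv(\sigma\A\nabla f+F)=0$ is bounded on fields that are in $L^2$ and piecewise in $C^\alpha$. By a Neumann series, $h\mapsto\nabla\phi$ is analytic from $\E$ into that space. Thus $N:\E\to H^{-1/2}\cap C^\alpha$ is analytic, and Lipschitz on bounded sets.

A dot will denote the derivative with respect to $h$ in a direction $g$. Let $h,g\in H^\infty$, $c\in\R$, $\tilde g=g-c$ and $\chi=\dot\phi-\tilde g\phi_y$. Differentiating \eqref{ALE} and using $\p_yw_n=-\dv_xU'$ gives
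\[
\dot w=-\sigma\A\nabla\chi+\big(\p_y(\tilde gU'),-\dv_x(\tilde gU')\big).
\]
The last field is divergence-free in each half-space. Therefore, as a function of the Eulerian variables, $\chi$ is harmonic in $\Omega^\pm$ with finite energy, and on $\Gamma$
\begin{equation}\label{shape}
\chi^--\chi^+=a\tilde g+c,\qquad -\sigma^\pm\nabla\chi^\pm\cdot\nu=\dot N+\dv_x(\tilde gU'^\pm).
\end{equation}
Moreover, $\mu\dot U=-(\nabla\chi)\circ\psi$ wherever $\tilde g=0$.

\subsection{The dependence of the velocity on the interface}
Here constants depend on $d,\mu^\pm,\alpha$ and on a bound $L$ for the slope. We put $M=1+\|U\|_\infty$, and fix a nonnegative mollifier $\varphi_r=r^{-d}\varphi(\cdot/r)$ with $\varphi\in C_c^\infty(B_1)$.

\begin{lemma}\label{ell}
Let $h,g\in\E$ and $\|\nabla h\|_\infty\le L$. Then
\begin{itemize}
\item[(a)] $[S]_\alpha\le CM[\nabla h]_\alpha$;
\item[(b)] $[\dot S]_\alpha\le CM[\nabla g]_\alpha+C[\nabla h]_\alpha(\|\dot S\|_\infty+M\|\nabla g\|_\infty)$;
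\item[(c)] $|\dot U(x,y)|\le CM|y|^{\alpha-1}[g]_\alpha$;
\item[(d)] $\|\varphi_r*\dot N\|_\infty\le CMr^{\alpha-1}[g]_\alpha$ for all $r>0$.
\end{itemize}
\end{lemma}

The constants in (c) and (d) involve no regularity of $h$ beyond its slope. This is what lets us reach the initial time.

\begin{proof}
The function $\Pi=p\circ\psi=\phi-(y+h)\mathbf 1_{y<0}$ and its derivative solve
\[
\dv(\sigma\A\nabla\Pi+\sigma\rho e_n)=0,\qquad\dv(\sigma\A\nabla\dot\Pi+\sigma\dot\A\nabla\Pi)=0 .
\]
Apply Proposition \ref{Sch} on balls of radius $[\nabla h]_\alpha^{-1/\alpha}$, and use the supremum norm for more distant pairs of points. This proves (a) and (b).

For (c), we may assume $h,g\in H^\infty$. Indeed, mollifications converge in $H^{1/2}\cap C^{1,\alpha/2}$ and increase neither $L$ nor $[g]_\alpha$. Fix $(x_0,y_0)$, and put $r=|y_0|$, $c=g(x_0)$ and $X_0=\psi(x_0,y_0)$. Let $B$ be a ball centered at $X_0$, of radius $c(L)r\le r/2$, whose double misses $\Gamma$. Let $F$ be a unit vector $e$ times a radial bump of mass one supported in $B$. By the mean value property,
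\[
\mu\,e\cdot\dot U(x_0,y_0)=-\int F\cdot\nabla\chi .
\]
Let $\Phi$ be the finite-energy solution of $\dv(\sigma\nabla\Phi)=\dv F$, in Eulerian variables.

\emph{Step 1: decay of $\Phi$.} We have $\|\nabla\Phi\|_{L^2}\le Cr^{-n/2}$. Let $R\ge r$, let $G\in L^2$ vanish in $B_R(X_0)$, and solve $\dv(\sigma\nabla\Psi)=\dv G$. By Proposition \ref{DG},
\[
\Big|\int G\cdot\nabla\Phi\Big|=\Big|\int F\cdot\nabla\Psi\Big|\le \frac Cr\operatorname*{osc}_B\Psi\le \frac Cr\Big(\frac rR\Big)^\gamma R^{1-n/2}\|G\|_{L^2}.
\]
Hence
\begin{equation}\label{decay}
\|\nabla\Phi\|_{L^2(|X-X_0|>R)}\le C(R/r)^{1-\gamma}R^{-n/2}.
\end{equation}

\emph{Step 2: the trace of $\nabla\Phi$.} If a ball $B_{2\varrho}$ centered on $\Gamma$ misses $B$, then
\begin{equation}\label{rellich}
\int_{\Gamma\cap B_\varrho}|\nabla\Phi^\pm|^2\le \frac C\varrho\int_{B_{2\varrho}}|\nabla\Phi|^2 .
\end{equation}
For $\mu^+=\mu^-$ this is an interior estimate for harmonic functions. Otherwise, consider the field $\sigma(|\nabla\Phi|^2e_n-2\Phi_y\nabla\Phi)$, which is divergence-free in each phase. Let $\hat\nu=\nu/|\nu|$. The flux $j=\sigma\nabla\Phi\cdot\hat\nu$ and the tangential gradient $\nabla_\Gamma\Phi$ are continuous across $\Gamma$, so the normal component of this field jumps by
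\[
(\sigma^+-\sigma^-)\,\hat\nu_n\big(|\nabla_\Gamma\Phi|^2+\mu^+\mu^-j^2\big).
\]
This has a fixed sign, and testing with a cutoff gives \eqref{rellich}. By \eqref{decay}, \eqref{rellich} and a covering, the integral of $|\nabla\Phi^\pm|$ over $\{R\le|x-x_0|\le2R\}$ is at most $Cr^{\gamma-1}R^{-\gamma}$ for $R\ge r$. Over $\{|x-x_0|\le r\}$ it is at most $C/r$. Since $\alpha<\gamma$,
\begin{equation}\label{moment}
\int_{\R^d}(r+|x-x_0|)^\alpha|\nabla\Phi^\pm(x,h(x))|\,dx\le Cr^{\alpha-1}.
\end{equation}

\emph{Step 3: Green's identity.} The field $z=F-\sigma\nabla\Phi$ is divergence-free. Testing it in $\Omega^-$ with a cutoff at scale $R\to\infty$, and using \eqref{decay}, shows that $\int z\cdot\nu\,dx=0$. By \eqref{shape},
\begin{align*}
\int F\cdot\nabla\chi&=\int z\cdot\nabla\chi+\int\sigma\nabla\chi\cdot\nabla\Phi\\
&=\int_{\R^d}\tilde g\,\big(a\,z\cdot\nu-(U'^+-U'^-)\cdot\nabla_x(\Phi|_\Gamma)\big)\,dx .
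\end{align*}
As $|\tilde g|\le[g]_\alpha|x-x_0|^\alpha$, (c) follows from \eqref{moment}.

For (d), let $\Theta=\varphi_r(x_0-x)\vartheta(y/r)$, where $\vartheta\in C_c^\infty$ equals $1$ near $0$. Then $\varphi_r*\dot N(x_0)=\int_{y<0}\dot w\cdot\nabla\Theta$, and
\[
\dot w=(\dot U',\dot U_n-\nabla h\cdot\dot U')-(0,\nabla g\cdot U').
\]
The first part is controlled by (c), since $|y|^{\alpha-1}$ is locally integrable. For the second, $\dv w=0$ gives $\int_{y<0}\nabla g\cdot U'\,\Theta_y=-\int_{y<0}\tilde g\,w\cdot\nabla\Theta_y$, which is at most $CMr^{\alpha-1}[g]_\alpha$.
\end{proof}

\begin{lemma}\label{comp}
There is $\delta_0>0$ with the following property. If $h\in\E$, $\|\nabla h\|_\infty\le L$ and $r^\alpha[\nabla h]_\alpha\le\delta_0$, then
\begin{equation}\label{comp1}
M\le2+2\sup_{|y|\ge r}|U|,\qquad \|\dot S\|_\infty+r^\alpha[\dot S]_\alpha\le CM|g|_r .
\end{equation}
If $h_1$ and $h_2$ both satisfy these hypotheses and $|h_1-h_2|_r\le1$, then $M_2\le CM_1$ and
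\begin{equation}\label{comp2}
\|S_1-S_2\|_\infty+r^\alpha[S_1-S_2]_\alpha\le CM_1|h_1-h_2|_r .
\end{equation}
\end{lemma}

\begin{proof}
For any $f$, $\|f\|_\infty\le\sup_{|y|\ge r}|f|+r^\alpha[f]_\alpha$. Taking $f=U$ and using (a) gives the first bound. Taking $f=\dot S$ and using (c) gives $\|\dot S\|_\infty\le CM|g|_r+r^\alpha[\dot S]_\alpha$. We insert (b) and absorb the term $C\delta_0\|\dot S\|_\infty$. Finally, integrate \eqref{comp1} along the segment from $h_1$ to $h_2$, using Gronwall's inequality to bound $M$.
\end{proof}

\subsection{Freezing the coefficients}
\begin{lemma}\label{frozen}
Let $\kappa\ge0$. Suppose that $\Sigma=(\nabla g,\nabla\phi)$ and $w$ are bounded on $\R^n\times(t_0,t)$, and that
\[
\dv w=0,\qquad \phi^--\phi^+=g,\qquad (1+\kappa\Lambda)g_t=w_n|_{y=0}.
\]
Let $S_0=(\xi,P^\pm)$ be constant in each half-space, with $a_0:=1+P_n^+-P_n^->0$, and let $F=w-DW(S_0)\Sigma$. Fix $X_0=(x_0,0)$, $k\in\mathbb Z$ and $m\ge0$, and put
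\[
\omega=\frac{2^k}{1+\kappa2^k},\qquad \langle F(s)\rangle=\inf_{\mathcal P}\sup_X\frac{|F(X,s)-\mathcal P(X)|}{(1+2^k|X-X_0|)^m},
\]
where $\mathcal P$ ranges over the fields that are polynomial in each half-space. Then
\[
|\Delta_kg(x_0,t)|\le Ce^{-c\omega(t-t_0)}\|\Delta_kg(t_0)\|_\infty+C2^{-k}\int_{t_0}^t\omega e^{-c\omega(t-s)}\langle F(s)\rangle\,ds .
\]
The constants depend only on $d,\mu^\pm,m$ and on upper bounds for $|S_0|$ and $1/a_0$.
\end{lemma}

\begin{proof}
Put $\chi^\pm=\phi^\pm-P_n^\pm g$ and $v^\pm=-\sigma^\pm(P'^\pm-P^\pm_n\xi)$. Then
\[
w+(0,v\cdot\nabla g)=-\sigma\A(\xi)\nabla\chi+F,\qquad \chi^--\chi^+=a_0g ,
\]
and the left side of the first identity is divergence-free in each half-space. Define
\[
|\zeta|_\xi=\big((1+|\xi|^2)|\zeta|^2-(\xi\cdot\zeta)^2\big)^{1/2}\ge|\zeta|,\qquad \ell^\pm(\zeta)=\frac{i\xi\cdot\zeta\mp|\zeta|_\xi}{1+|\xi|^2}.
\]
Let $\theta$ be a Schwartz function with spectrum in an annulus. The functions $\Theta^\pm=e^{y\ell^\pm(D)}\theta$ decay in $\{\pm y>0\}$ and solve $\dv(\A(\xi)\nabla\Theta^\pm)=0$. On $\{y=0\}$ they satisfy $(\A(\xi)\nabla\Theta^\pm)_n=\mp|D|_\xi\theta$. Test with $\mu^\pm\Theta^\pm$ in the two half-spaces and subtract. With $b=\mu^+v^++\mu^-v^-$, we get
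\begin{equation}\label{ident}
\int\big(w_n+b\cdot\nabla g+a_0|D|_\xi g\big)\theta\,dx=\mu^-\!\!\int_{y<0}\!F\cdot\nabla\Theta^--\mu^+\!\!\int_{y>0}\!F\cdot\nabla\Theta^+ .
\end{equation}
At time $s$, choose
\[
\theta=(1+\kappa\Lambda)^{-1}\exp\Big(-(t-s)\frac{a_0|D|_\xi-b\cdot\nabla}{1+\kappa\Lambda}\Big)\Delta_k\delta_{x_0}.
\]
The left side of \eqref{ident} is then $\frac d{ds}\int g\,(1+\kappa\Lambda)\theta\,dx$, and this integral equals $\Delta_kg(x_0,t)$ at $s=t$.

As a function of $2^{-k}\zeta$, the symbol of $\nabla\Theta^\pm$ is supported in a fixed annulus, and each of its derivatives is $O(\omega e^{-c\omega(t-s)}e^{-c2^k|y|})$. Therefore
\[
|\nabla\Theta^\pm|\le C\omega e^{-c\omega(t-s)}2^{kd}(1+2^k|X-X_0|)^{-m-n-1}.
\]
Also, $\nabla\Theta^\pm$ annihilates polynomials in $x$. The same symbol estimate bounds the term at $s=t_0$, and integration in $s$ finishes the proof.
\end{proof}

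We will use the remainder
\[
E(S)=W(S)-W(S_0)-DW(S_0)(S-S_0).
\]
It is a cubic polynomial in $S-S_0$ with no constant or linear part.

\section{The approximate $\kappa$-problem}
In this section and the next, $h_0$ is as in Theorem \ref{thm1} and $L=K+1$. Constants depend only on $d,\mu^\pm,K,\lambda$.

\subsection{The regularized initial interface}
Write $\Delta_kh_0$ as an average of second differences. By \eqref{H2}, $2^k\|\Delta_kh_0\|_\infty\le C\varepsilon+C(1+2^kR)^{-1}$. Thus
\[
Z:=\sup_k\,\min(1,2^kT)^\alpha\,2^k\|\Delta_kh_0\|_\infty\le C(\varepsilon+c_*^\alpha)
\]
is as small as we wish. Let $\bar h(t)=e^{-t\Lambda}h_0$. Then $\|\nabla\bar h\|_\infty\le K$, and $\|\Delta_k\bar h(t)\|_\infty\le Ce^{-c2^kt}\|\Delta_kh_0\|_\infty$ gives
\begin{equation}\label{hbar}
\|\bar h\|_T+\sup_{0<t<T}t\,|\bar h_t(t)|_t\le CZ .
\end{equation}

\begin{lemma}\label{init}
If $Z$ is small, then for $0<s\le t<T$,
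\begin{gather*}
M[\bar h(t)]\le4+4K,\qquad \RT[\bar h(t)]\ge\lambda-CZ,\\
\|S[\bar h(t)]-S[\bar h(s)]\|_\infty\le CZ\log(t/s).
\end{gather*}
\end{lemma}

\begin{proof}
Write $M(t)=M[\bar h(t)]$, and fix a finite $T'\le T$. By \eqref{energy} and Proposition \ref{DG}, the pressures are locally $C^\gamma$, uniformly in space and in $t$. Proposition \ref{Sch} at scale $t$ then gives $M(t)\le C_0t^{\gamma-1}$ on $(0,T')$, where $C_0$ may depend on $h_0$ and $T'$.

As $s\to0$, $\bar h(s)\to h_0$ in $H^{1/2}$ and $\nabla\bar h(s)\to\nabla h_0$ boundedly a.e. Hence $U[\bar h(s)]\to U[h_0]$ in $L^2$. Integrate Lemma \ref{ell}(c) over $0<s<t$ at points with $|y|\ge t$. With \eqref{comp1} and \eqref{hbar}, this gives
\[
M(t)\le2+2K+CZt^{\alpha-1}\int_0^tM(s)s^{-\alpha}ds .
\]
For small $Z$, the function $m=(M-4-4K)_+$ satisfies
\[
m(t)\le CZt^{\alpha-1}\int_0^tm(s)s^{-\alpha}ds .
\]
So the finite number $\sup_{t<T'}t^{1-\gamma}m(t)$ is at most $CZ/(\gamma-\alpha)$ times itself, and it vanishes.

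Next, Lemma \ref{ell}(d) gives $|\varphi_t*(N(\bar h(t))-N(h_0))|\le CZ$, and (a) gives $|N(\bar h(t))-\varphi_t*N(\bar h(t))|\le CZ$. Since $\varphi_t*\RT[h_0]\ge\lambda$, the second claim follows. For the third, \eqref{comp1} and \eqref{hbar} give $\|\p_tS[\bar h(t)]\|_\infty\le CZ/t$.
\end{proof}

\begin{remark}\label{besov}
Suppose only that $h_0\in H^{1/2}\cap B^1_{\infty,1}$. Summing over dyadic blocks gives $\int_0^\infty|\bar h_t|_t\,dt\le C\|h_0\|_{\dot B^1_{\infty,1}}$. Since \eqref{comp1} applies to $\bar h(t)$ for small $t$, Gronwall's inequality shows that $u_0$ is bounded. If the norm is small, we may integrate from $t=\infty$, and we find $\|u_0\|_\infty\le C\|h_0\|_{\dot B^1_{\infty,1}}$.
\end{remark}

The next statement does not use the evolution equation.

\begin{proposition}\label{state}
Let $Z\le\delta$, with $\delta$ small enough. Let $h(0)=h_0$ and $\|h\|_{T'}\le\delta$, where $T'\le T$. For almost all $s\le t<T'$ at which $h$ belongs to $H^{1/2}$,
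\begin{gather*}
\|\nabla h(t)\|_\infty\le L,\qquad M(t)\le C,\qquad \RT[h(t)]\ge\lambda/2,\\
[S(t)]_\alpha\le C[\nabla h(t)]_\alpha,\qquad \|S(t)-S(s)\|_\infty\le C\delta(t/s)^\alpha .
\end{gather*}
\end{proposition}

\begin{proof}
Integrating the bounds for $[h_t]_\alpha$ and $[\bar h_t]_\alpha$ gives $|h(t)-\bar h(t)|_t\le C\delta$. Hence $\|\nabla h(t)\|_\infty\le K+C\delta\le L$. By \eqref{comp2}, $\|S[h(t)]-S[\bar h(t)]\|_\infty\le C\delta$. Now use Lemmas \ref{init} and \ref{ell}(a).
\end{proof}

\subsection{The construction of approximate solutions}
For $0<\kappa<T$, the $\kappa$-problem is
\begin{equation}\label{kappa}
h=\bar h\quad\text{on }[0,\kappa],\qquad (1+\kappa\Lambda)h_t=N(h)\quad\text{for }t>\kappa .
\end{equation}
The operator $(1+\kappa\Lambda)^{-1}=\int_0^\infty e^{-s}e^{-s\kappa\Lambda}ds$ is convolution with a probability measure, and it maps $H^{-1/2}\cap C^\alpha$ into $\E$. So \eqref{kappa} is an ordinary differential equation in $\E$, whose solution continues as long as it stays bounded. By \eqref{energy},
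\begin{equation}\label{kenergy}
\frac d{dt}\Big(\|h\|_{L^2}^2+\kappa\|h\|_{\dot H^{1/2}}^2\Big)+2\int\mu|u|^2=0\qquad(t>\kappa).
\end{equation}

\section{Proof of Theorem \ref{thm1}: Existence and uniqueness}
We will use twice the elementary bound
\begin{equation}\label{time}
\int_0^t\omega e^{-c\omega(t-s)}s^{-2\alpha}ds\le Ct^{-2\alpha}\min(1,2^kt).
\end{equation}

\subsection{$\kappa$-independent estimates}
Suppose that the solution of \eqref{kappa} satisfies $\|h\|_{T'}\le\delta'$, where $Z\le\delta'$ and $\delta'$ is small. Fix $x_0$ and $t\in(\kappa,T')$. We apply Lemma \ref{frozen} to $g=h$, with $t_0=\kappa$, $m=1$ and $S_0=S^\pm(X_0,t)$. By \eqref{a} and Proposition \ref{state}, $|S_0|\le C$ and $a_0\ge c$.

In each half-space, $F-E(S)$ is constant, and Proposition \ref{state} gives
\[
|E(S(X,s))-E(S(X_0,s))|\le C\delta'^2s^{-2\alpha}|X-X_0|^\alpha(t+|X-X_0|)^\alpha .
\]
So $\langle F(s)\rangle\le C\delta'^22^{-k\alpha}(t+2^{-k})^\alpha s^{-2\alpha}$. By \eqref{time},
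\begin{align*}
t^\alpha2^{k(1+\alpha)}|\Delta_kh(x_0,t)|\le{}&C(2^kt)^\alpha e^{-c\omega(t-\kappa)-c2^k\kappa}\,2^k\|\Delta_kh_0\|_\infty\\
&+C\delta'^2\big(1+(2^kt)^{-1}\big)^\alpha\min(1,2^kt).
\end{align*}
Since $2^kt\le(1+2^k\kappa)(1+\omega(t-\kappa))$, the first term is at most $CZ$. The second is at most $C\delta'^2$. Also $[h_t]_\alpha\le[N(h)]_\alpha\le C[\nabla h]_\alpha$. Together with \eqref{hbar}, this proves
\[
\|h\|_{T'}\le C_1(Z+\delta'^2).
\]

Enlarge $C_1\ge1$ so that $\|h\|_{T'}\le 2C_1Z$ for $T'$ just above $\kappa$. Take $\delta'=4C_1Z$, with $Z$ so small that $\delta'^2\le Z$. The bound $\|h\|_{T'}\le\delta'$ then improves to $\|h\|_{T'}\le\delta'/2$, and by continuity it persists. In view of \eqref{kenergy}, $h$ stays bounded in $\E$. It therefore exists on $[0,T)$, with $\|h\|_T\le4C_1Z$.

\subsection{Passing to the limit as $\kappa\to0$}
For $t>\kappa$, both $\nabla h$ and $h_t$ are uniformly bounded, and $\bar h(\kappa)\to h_0$ uniformly. Along a subsequence, $h$ converges locally uniformly, and by the H\"older bound so does $\nabla h$ for $t>0$. By \eqref{kenergy}, $\nabla\phi$ converges weakly in $L^2$ of space-time. Hence \eqref{ALE} passes to the limit, while $\kappa\Lambda h_t\to0$ in distributions.

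The limit is a solution with $\|h\|_T\le4C_1Z$, and Proposition \ref{state} gives the other bounds. Since $h\in L^2_{loc}H^{1/2}$ and $h_t\in L^2_{loc}H^{-1/2}$, the energy identity follows from \eqref{energy}. Smoothness is proved in Section \ref{sec6}.

\subsection{The uniqueness of the solution}
Let $h_1,h_2$ be solutions with datum $h_0$ and $\|h_i\|_{T'}\le\delta$. Put $g=h_1-h_2$ and
\[
Y=\operatorname*{ess\,sup}_{0<t<T'}|g(t)|_t\le C\delta .
\]
By \eqref{comp2}, $\Sigma=S_1-S_2$ satisfies $\|\Sigma(s)\|_\infty+s^\alpha[\Sigma(s)]_\alpha\le CY$.

Apply Lemma \ref{frozen} to $g$, with $\kappa=t_0=0$ and $S_0=S_1^\pm(X_0,t)$. Now $F=E(S_1)-E(S_2)=\mathcal M\Sigma$, where $\mathcal M=\int_0^1DE(S_2+\theta\Sigma)\,d\theta$. Proposition \ref{state} gives $|\mathcal M(X_0,s)|\le C\delta(t/s)^\alpha$ and $[\mathcal M(s)]_\alpha\le C\delta s^{-\alpha}$. Thus $\langle F(s)\rangle\le C\delta Y2^{-k\alpha}t^\alpha s^{-2\alpha}$, and by \eqref{time},
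\[
\|\Delta_kg(t)\|_\infty\le C\delta Y\,2^{-k}(2^kt)^{-\alpha}\min(1,2^kt).
\]
This implies $Y\le C\delta Y$. For small $\delta$ we conclude that $Y=0$, and so $g=0$. We fix such a $\delta$, and then choose $\varepsilon$ and $c_*$ so small that $4C_1Z\le\delta$.

\subsection{Proof of Corollary \ref{cor}}
We have $h_0=\phi^--\phi^+$ and $\nabla_x\phi=-\mu(U'+U_n\nabla h_0)$. Hence $\|\nabla h_0\|_\infty\le\varepsilon_0(1+\|\nabla h_0\|_\infty)$. For small $\varepsilon_0$, conditions \eqref{H1} and \eqref{H2} hold with $K=1$, $\lambda=1/2$ and $R=\infty$. \qed

\section{Instantaneous parabolic smoothing}\label{sec6}
The following local statement completes the proof of Theorem \ref{thm1}. It is also used for Theorem \ref{thm2}.

\begin{proposition}\label{smooth}
Let $h$ be a solution on $[t_1,t_2]$ with $\|\nabla h\|_{C^{\alpha'}}+\|u\|_\infty\le M_0$, where $\alpha'\in(0,1)$. Then $S$ is H\"older continuous in $(X,t)$ in each half-space, with constants depending only on $M_0,\alpha',d,\mu^\pm$.

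If $\RT\ge\lambda>0$ on $B_{2\varrho}\times[t_1,t_2]$, then $\|\nabla h(t_2)\|_{C^m(B_\varrho)}\le C_m$ for every $m$. If instead $\RT\le-\lambda$ there, the same bounds hold for $h(t_1)$. The constant $C_m$ depends only on $m,M_0,\alpha',\lambda,\varrho,t_2-t_1,d,\mu^\pm$.
\end{proposition}

\begin{proof}
Lowering $\alpha$, we may assume $\alpha\le\alpha'$. By Lemma \ref{ell}(a), $[S]_\alpha+[h_t]_\alpha\le C$. Thus $|h(t)-h(s)|_r\le Cr^\alpha$ for $r=|t-s|$, and \eqref{comp2} gives $\|S(t)-S(s)\|_\infty\le C|t-s|^\alpha$.

Let $\RT\ge\lambda$, and suppose that $\nabla h(t)$ is bounded in $C^{j\alpha}$ on a cylinder with top at $t_2$. We show that it is bounded in $C^{(j+1)\alpha}$ on any smaller such cylinder. Note that $j\alpha$ is never an integer.

Fix $(x_0,t)$ in an intermediate cylinder, and let $S_0=S^\pm(X_0,t)$. By Proposition \ref{Sch}, $S(s)$ is piecewise $C^{j\alpha}$ near $X_0$. Let $\mathcal T^\pm$ be its Taylor polynomials at $X_0$, so that $|S(s)-\mathcal T|\le C|X-X_0|^{j\alpha}$ for all $X$. Since $DE(S_0)=0$, for some $m'=m'(j)$ we have
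\[
|E(S(s))-E(\mathcal T)|\le C|X-X_0|^{j\alpha}\big(|X-X_0|+t-s\big)^\alpha(1+|X-X_0|)^{m'} .
\]
As $E(\mathcal T)$ is piecewise polynomial, $\langle F(s)\rangle\le C2^{-kj\alpha}(2^{-k}+t-s)^\alpha$ for $k\ge0$, provided the weight exponent in Lemma \ref{frozen} is large. That lemma, with $\kappa=0$, gives
\[
|\Delta_kh(x_0,t)|\le C2^{-k(1+(j+1)\alpha)} .
\]
Each derivative of $\Delta_kh$ is the convolution of $\Delta_kh$ with a Schwartz kernel at scale $2^{-k}$, and $\|\Delta_kh\|_\infty\le C2^{-k}$ globally. So on a smaller ball, $\nabla^l\Delta_kh$ obeys the same bound multiplied by $2^{kl}$. Summing in $k$ completes the induction.

If $\RT\le-\lambda$, we reverse time. This changes the signs of $a_0$ and $b$ in the equation obtained from \eqref{ident}, and the same proof applies.
\end{proof}

\section{Proof of Theorem \ref{thm2}: Ill-posedness}\label{sec7}
From now on $A_\mu\ne0$.

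\subsection{A model problem}
Gravity can be removed by the classical change of frame
\[
v=A_\mu u+e_n,\qquad \pi=A_\mu(p+\rho y)-\mu y .
\]
The function $\pi$ is continuous across $\Gamma$, the field $v=-\sigma\nabla\pi$ is divergence-free, and $\RT=v\cdot\nu$.

A \emph{state} is a pair $(V,\tau)\in\R\times\R^d$. It defines the flat solution $\pi_0=\tau\cdot x-\mu^\pm Vy$. For a bump $\beta\in H^\infty(\R^d)$, let $\pi_\beta$ solve $\dv(\sigma\nabla\pi_\beta)=0$, with interface $\{y=\beta\}$ and $\nabla(\pi_\beta-\pi_0)\in L^2$. On that interface, put
\[
v_\beta=-\sigma\nabla\pi_\beta,\qquad V_\beta=v_\beta\cdot(-\nabla\beta,1),\qquad f=\pi_\beta-\tau\cdot x,\qquad\tau_\beta=\tau+\nabla f .
\]
These quantities are linear in the state and analytic in $\beta$. The state $(1,0)$ gives the original problem, with $V_\beta=\RT[\beta]$.

Let $G^\pm$ be the nonnegative Dirichlet-to-Neumann operators of the two phases. Then
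\[
\mu^\pm V_\beta=\tau\cdot\nabla\beta+\mu^\pm V\pm G^\pm(f+\mu^\pm V\beta).
\]
We use the Craig--Sulem expansion \cite{CS}
\[
G^\pm=\Lambda\mp G_1+O(\beta^2),\qquad G_1f=-\Lambda(\beta\Lambda f)-\dv(\beta\nabla f).
\]
Eliminating $V_\beta$ from the two equations, and then adding them, we obtain
\begin{align}
f&=-A_\mu\Lambda^{-1}(\tau\cdot\nabla\beta)-2\mu^+\mu^-V\beta+O(\beta^2),\label{f}\\
V_\beta&=V+2\tau\cdot\nabla\beta-A_\mu V\Lambda\beta+2A_\mu G_1\Lambda^{-1}(\tau\cdot\nabla\beta)+O(|V|\beta^2+|\tau|\beta^3).\label{V}
\end{align}
Here $O(\beta^j)$ means terms of order at least $j$ in $\beta$, measured in Sobolev norms of any fixed high order. For the state $(1,0)$, the quadratic term of $f$ is
\begin{equation}\label{f2}
-2\mu^+\mu^-A_\mu\Lambda^{-1}G_1\beta=\mu^+\mu^-A_\mu\big(2\beta\Lambda\beta-\Lambda(\beta^2)\big).
\end{equation}
We recall that $\Lambda f(x)=c_d\,\mathrm{p.v.}\!\int(f(x)-f(z))|x-z|^{-d-1}dz$.

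\subsection{Inserting a bump at a small scale}
If $h$ vanishes near the origin, \emph{its state} is $V=\RT[h](0)$, $\tau=\nabla_x\pi(0)$. We write $v^\pm[h]$ for the traces of $v$ as functions of $x$. We also set
\[
\RT'[h]=D\RT(h)[N(h)],
\]
which is the time derivative of $\RT$ along the flow.

\begin{lemma}\label{insert}
Let $h\in C_c^\infty$ vanish near $0$ and have state $(V,\tau)$. Let $\beta\in C_c^\infty$ and $h_r=h+r\beta(\cdot/r)$. As $r\to0$,
\begin{gather}
(v^\pm[h_r]-v^\pm[h])(r\,\cdot)\to v^\pm_\beta-v^\pm_0\quad\text{in every }H^m(\R^d),\label{ins1}\\
r\,\RT'[h_r](r\,\cdot)\to V_\beta':=A_\mu^{-1}D_\beta V_\beta\,[V_\beta-V]\quad\text{locally uniformly}.\label{ins2}
\end{gather}
The convergence is uniform over bounded multiples of $\beta$.
\end{lemma}

\begin{proof}
Rescale space by $r$. The interface $h(r\,\cdot)/r$ vanishes on balls that exhaust $\R^d$, and its derivatives are uniformly bounded. The rescaled potential $\pi^{(r)}=(\pi(r\,\cdot)-\pi(0))/r$ converges to $\pi_0$, locally and piecewise smoothly.

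Let $\sigma^{(r)}$ and $\sigma_r$ be the rescaled coefficients for $h$ and $h_r$. The function $d_r=(\pi[h_r]-\pi[h])(r\,\cdot)/r$ has finite energy and solves
\[
\dv(\sigma_r\nabla d_r)=\dv\big((\sigma^{(r)}-\sigma_r)\nabla\pi^{(r)}\big).
\]
The field on the right has fixed compact support and converges in $L^2$, and $\sigma_r$ converges pointwise. So $\nabla d_r\to\nabla(\pi_\beta-\pi_0)$ in $L^2(\R^n)$. Proposition \ref{Sch} upgrades this to locally smooth convergence of the traces. Outside a fixed ball, $d_r$ solves the homogeneous equation. There the same proposition, summed over unit balls, bounds the $H^m$ tails of the traces by the $L^2$ tails of $\nabla d_r$, which are uniformly small. This proves \eqref{ins1}.

In particular, $D_r=(\RT[h_r]-\RT[h])(r\,\cdot)$ converges to $V_\beta-V$ in every $H^m$. We split
\[
N(h_r)=N(h)+A_\mu^{-1}D_r(\cdot/r).
\]
By \eqref{comp1} at a scale comparable to $r$, the direction $N(h)$ contributes $O(r^\alpha)$ to $r\RT'[h_r]$. After rescaling, the contribution of the other direction is given by \eqref{shape}, with $g=A_\mu^{-1}D_r$ and $c=0$. The coefficients of this system converge boundedly and locally smoothly, and its data converge in every $H^m$. Its solution therefore converges in energy and locally smoothly. The limit system is \eqref{shape} for the model problem, and \eqref{ins2} follows. The argument allows the multiple of $\beta$ to vary along a convergent sequence, which gives uniformity.
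\end{proof}

Up to errors that vanish as $r\to0$, an insertion thus has three effects.
\begin{itemize}
\item If $\beta$ vanishes near $0$, the new state is $(V_\beta(0),\tau_\beta(0))$.
\item The new infimum of $\RT$ is $\min(\inf\RT[h],\inf V_\beta)$.
\item The new supremum of $|v|$ is at most $\max(\sup|v[h]|,\sup|v_\beta|)$.
\end{itemize}
The last bound holds in all of $\R^n$, by the maximum principle in each phase.

\subsection{An almost tangential flow}
\begin{proposition}\label{tangential}
For $q>1$ and $\eta>0$, there is $h\in C_c^\infty$, vanishing near $0$, such that
\[
\|h\|_{C^1}+\|h\|_{B^{1+d}_{1,q}}<\eta,\qquad\inf\RT[h]>0,\qquad\|u\|_\infty\le C(d,\mu^\pm),
\]
and whose state satisfies $0<V<\eta$ and $\frac12<|\tau|<2$.
\end{proposition}

\begin{proof}
Start with a small nonzero multiple of a bump supported in $\{x_1>0\}$. Near the origin, the linear term in \eqref{f} vanishes, and \eqref{f2} equals
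\[
\mu^+\mu^-A_\mu c_d\int\beta(z)^2|x-z|^{-d-1}dz .
\]
The $x_1$-derivative of this function at $0$ is not zero. So the state $(V^0,\tau^0)$ has $V^0$ close to $1$ and $\tau^0\ne0$, with $|\tau^0|$ as small as we like. Define $\ell$ by $e^{\ell/d}|\tau^0|=1$.

Fix a radial bump $\beta_1$, supported in an annulus, with $A_\mu\Lambda\beta_1(0)=1$. By symmetry, $-\Lambda^{-1}\nabla^2\beta_1(0)=d^{-1}\Lambda\beta_1(0)\,\mathrm{Id}$. According to \eqref{f} and \eqref{V}, inserting $\epsilon\beta_1$ at a small enough scale changes the state by
\begin{equation}\label{step}
(V,\tau)\mapsto\big((1-\epsilon)V,\ (1+\epsilon/d)\tau\big)+O\big(\epsilon^2(|V|+|\tau|)\big).
\end{equation}
Perform $J$ such insertions, with $\epsilon=\ell/J$, at scales $1>r_1\gg r_2\gg\dots\gg r_J$. As $J\to\infty$, the states follow the curve $(e^{-s}V^0,e^{s/d}\tau^0)$, $0\le s\le\ell$. At its endpoint, $V=|\tau^0|^dV^0$ and $|\tau|=1$.

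Along this curve, $V+|\tau|\le3$, and $V$ has a positive lower bound independent of $J$. So for large $J$, each model satisfies $V_\beta\ge V/2$ and $|v_\beta|\le C(d,\mu^\pm)$. This gives the bounds on $\RT$ and $u$.

The bumps have disjoint supports, so the insertions add $O(\ell/J)$ to the $C^1$ norm. Moreover,
\[
2^{k(1+d)}\|\Delta_k(r\beta_1(\cdot/r))\|_{L^1}\le C\min\big(2^kr,(2^kr)^{-1}\big),
\]
and $r_{j+1}\le r_j/2$. Hence the insertions add $O(\ell J^{1/q-1})$ to the Besov norm. This tends to $0$ because $q>1$.
\end{proof}

\begin{remark}\label{example}
Start instead from $h=0$, and insert infinitely many bumps $\pm\epsilon\beta_1$ with $\epsilon$ small and fixed. By symmetry, $\tau=0$ throughout. By \eqref{step}, we can choose the signs so that $|V-1|\le C\epsilon$ at every stage. The limit is Lipschitz and has $\|u_0\|_\infty\le C\epsilon$, so Corollary \ref{cor} applies. It is neither in $C^1$ nor in $H^{1+d/2}$.
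\end{remark}

\subsection{The last bump}\label{last}
Take $h$ from Proposition \ref{tangential}, and rotate in $x$ so that $\tau=|\tau|e_1$. Put $\epsilon=V/(2|\tau|)$, which is as small as we wish. Dividing the state by $2|\tau|$ changes no signs, so we compute with the state $(\epsilon,e_1/2)$. For a fixed $\beta\in C_c^\infty$, \eqref{V} gives
\begin{equation}\label{Q}
V_{\epsilon\beta}=\epsilon(1+\p_1\beta)-\epsilon^2A_\mu Q(\beta)+O(\epsilon^3),\qquad Q(\beta)=\Lambda\beta-G_1\Lambda^{-1}\p_1\beta .
\end{equation}
Choose $\beta$ with $\p_1\beta(0)=-2$, and insert $\epsilon\beta$. This adds $O(\epsilon)$ to both norms. We obtain $h_*\in C_c^\infty$, arbitrarily small in $C^1\cap B^{1+d}_{1,q}$, with velocity bounded by a constant $C(d,\mu^\pm)$ and with $\RT[h_*](0)=-3\lambda$ for some $\lambda>0$.

\subsection{Nonexistence}
For $j\ge2$, say that a solution has \emph{order $j$} if its norm in $L^\infty(0,1/j;H^{1/2}\cap C^{1,1/j})$ is at most $j$. Every solution of the kind named in Theorem \ref{thm2} has order $j$ for some $j$.

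Suppose that a solution of order $j$ has a datum $h_0$ with $\RT[h_0](0)\le-2\lambda$. By the H\"older continuity in Proposition \ref{smooth}, $\RT\le-\lambda$ on a cylinder whose size depends only on $j$ and $\lambda$. The same proposition then gives $|\p_1^mh_0(0)|\le C(m,j)$ for all $m\ge1$, with constants independent of the solution.

By Borel's construction, there is a smooth function, supported in $B_1$ and arbitrarily small in $C^{d+3}$, whose sum $h_0$ with $h_*$ satisfies
\[
|\p_1^mh_0(0)|>\max_{j\le m}C(m,j)\qquad\text{for all }m>d+3 .
\]
For a small enough perturbation, $h_0$ obeys the bounds of Theorem \ref{thm2}, and $\RT[h_0](0)\le-2\lambda$. It is not the datum of a solution of any order. \qed

\section{Proof of Theorem \ref{thm3}: Rayleigh--Taylor breakdown}
We keep the setting of Section \ref{last}, with $q=2$, and choose the last bump differently.

\subsection{The time derivative at a zero}
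Differentiate \eqref{Q} with respect to the bump, in the direction $V_{\epsilon\beta}-\epsilon=\epsilon\p_1\beta+O(\epsilon^2)$. By translation invariance, $DQ(\beta)[\p_1\beta]=\p_1Q(\beta)$. Therefore
\begin{equation}\label{Vt}
V'_{\epsilon\beta}=A_\mu^{-1}\p_1V_{\epsilon\beta}-\epsilon^2\p_1Q(\beta)+O(\epsilon^3).
\end{equation}
Put $b=1+\p_1\beta$. The kernel of $\nabla\Lambda^{-1}$ is $-c_d\,x/|x|^{d+1}$, so
\begin{align*}
Q(\beta)(x)&=\Lambda(\beta b)-\beta\Lambda\p_1\beta+\nabla\beta\cdot\nabla\Lambda^{-1}\p_1\beta\\
&=c_d\,\mathrm{p.v.}\!\int\frac{\beta(x)-\beta(z)-\nabla\beta(x)\cdot(x-z)}{|x-z|^{d+1}}\,b(z)\,dz .
\end{align*}
Suppose that $b\ge0$, $\beta(0)=0$ and $\nabla\beta(0)=-e_1$. Then $b(0)=0$ and $\nabla b(0)=0$, so the $x_1$-derivative of the numerator vanishes at $x=0$. Hence
\begin{equation}\label{I}
-\p_1Q(\beta)(0)=(d+1)c_d\,I,\qquad I=\int\frac{z_1(z_1+\beta(z))\,b(z)}{|z|^{d+3}}\,dz .
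\end{equation}
If $d=1$, then $I>0$, because $z_1+\beta$ is nondecreasing. If $d\ge2$, we can make $I$ negative, as follows.

Let $\beta^0=-z_1\vartheta(|z|)$, where $\vartheta(|z|)$ is a smooth, nonnegative, radially nonincreasing bump supported in $B_1$ that equals $1$ only at the origin. Let $0\le\varpi\le1$ be a nonzero bump in the variables $z''=(z_2,\dots,z_d)$, supported in $\{3<|z''|<4\}$. Let $\zeta_m$ be a smooth function, supported in $[-4m,2]$, which
\begin{itemize}
\item decreases from $0$ to $-m$ on $[-4m,-m]$, with slope at least $-1/2$;
\item is constant on $[-m,1]$;
\item increases to $0$ on $[1,2]$.
\end{itemize}
Take $\beta=\beta^0+\beta^m$, where $\beta^m=\zeta_m(z_1)\varpi(z'')$. Then $b\ge0$, and $b$ vanishes only at $0$.

The two supports are disjoint, so
\[
I=O(m)+\int z_1\,\beta^m\p_1\beta^m\,|z|^{-d-3}dz .
\]
The last integrand is nonpositive. Since $\int_1^2\zeta_m\zeta_m'=-m^2/2$, the region $1<z_1<2$ contributes at most $-cm^2$. We fix $m$ so large that $I<0$.

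\subsection{A marginally stable interface}
Choose a ball $B$ around $0$ and $\delta_1>0$ such that, for $|\theta-1|\le\delta_1$, we have $\p_1Q(\theta\beta)\ge c>0$ in $B$ and $1+\theta\p_1\beta\ge c$ outside $B$. For small $\epsilon$, \eqref{Q} and \eqref{Vt} show that $V^\theta=V_{\epsilon\theta\beta}$ has three properties:
\begin{itemize}
\item[(i)] $\inf V^\theta>0$ for $\theta=1-\delta_1$;
\item[(ii)] $\inf V^\theta<0$ for $\theta=1+\delta_1$;
\item[(iii)] for $|\theta-1|\le\delta_1$, $(V^\theta)'<0$ wherever $V^\theta=0$ and $\nabla V^\theta=0$.
\end{itemize}

Insert $\epsilon\theta\beta$ into $h$ at a small scale $r$, and call the result $h^\theta$. Since $\inf\RT[h]>0$, Lemma \ref{insert} shows that the zeros of $\RT[h^\theta]$ lie in $rB$. By compactness, (i)--(iii) hold for $\RT[h^\theta]$ and $\RT'[h^\theta]$ once $r$ is small. Because $\RT\to1$ at infinity, these properties are stable under small perturbations in a high Sobolev norm. So they persist if we replace $h^\theta$ by $e^{s\Delta}h^\theta$ with $s>0$ small.

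By the intermediate value theorem, we find an entire function $h_*\in H^\infty$ with $\min\RT[h_*]=0$. Every zero of $\RT[h_*]$ is a critical point, so $\RT'[h_*]<0$ on the compact set of zeros. Moreover, $h_*$ is arbitrarily small in $C^1\cap H^{1+d/2}$, and its velocity is bounded by $C(d,\mu^\pm)$.

\subsection{Solving forward and backward in time}
We use translations as complex parameters, a device going back to Angenent \cite{An}. The map $N$ extends to a bounded holomorphic map from a complex ball around $h_*$ in $\E$ into $\mathcal F=H^{-1/2}\cap C^\alpha$. It commutes with real translations.

Let $\mathcal B_s$ be the space of those $f$ for which $z\mapsto f(\cdot+z)$ extends to a bounded holomorphic $\E$-valued map on $\{z\in\mathbb C^d:|z|<s\}$, with the supremum norm. For $s$ and $\|f\|_{\mathcal B_s}$ small, the map
\[
z\mapsto N\big((h_*+f)(\cdot+z)\big)
\]
is holomorphic with values in $\mathcal F$, and it depends on $f$ in a Lipschitz way. For real $z$, it equals $N(h_*+f)(\cdot+z)$. Since $\|f\|_\E\le C(\|f\|_{\mathcal F}+\|\nabla f\|_{\mathcal F})$, Cauchy's estimate in $z$ shows that $f\mapsto N(h_*+f)$ satisfies the hypotheses of Proposition \ref{CK}.

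We obtain a solution with $h(0)=h_*$, analytic in $x$, for $|t|\le t_*$. It is real by uniqueness. At $t=0$, $\p_t\RT=\RT'[h_*]$ is negative on the zero set of $\RT$. Hence, for small $t_*$,
\[
\inf\RT[h(-t_*)]>0>\inf\RT[h(t_*)],
\]
and the bounds on $h_*$ persist on $[-t_*,t_*]$. A shift in time gives the required solution.

Finally, suppose that $\varepsilon$ in Theorem \ref{thm1} were independent of $\lambda$. For small $\eta$, the datum $h(-t_*)$ would then launch a global stable solution. By uniqueness, applied on successive short intervals, that solution would coincide with $h$. This is a contradiction. \qed

\appendix
\section{Auxiliary results}
\subsection{Elliptic estimates}
The first result is the De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}, combined with Poincar\'e's inequality.

\begin{proposition}\label{DG}
There is $\gamma=\gamma(d,\mu^\pm)\in(0,1/2)$ with the following property. If $\sigma$ is measurable with values in $\{1/\mu^+,1/\mu^-\}$, and $\dv(\sigma\nabla f+F)=0$ in $B_R$, then for $r\le R/2$,
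\[
\operatorname*{osc}_{B_r}f\le C(r/R)^\gamma\big(R^{1-n/2}\|\nabla f\|_{L^2(B_R)}+R\|F\|_\infty\big).
\]
\end{proposition}

The second is the Schauder estimate for transmission problems across a hyperplane; see \cite[Chapter 3, \S16]{LU}. H\"older norms are taken on each side of $\{y=0\}$.

\begin{proposition}\label{Sch}
Let $\mathbf a$ be bounded and uniformly elliptic, with $R^\alpha[\mathbf a]_\alpha\le C_0$. If $\dv(\mathbf a\nabla f+F)=0$ in a ball $B_R$, then
\[
\|\nabla f\|_{L^\infty(B_{R/2})}+R^\alpha[\nabla f]_{\alpha,B_{R/2}}\le C\big(R^{-n/2}\|\nabla f\|_{L^2(B_R)}+\|F\|_\infty+R^\alpha[F]_\alpha\big).
\]
The $L^2$ term may be replaced by $R^{-1}\operatorname{osc}_{B_R}f$. If $\mathbf a$ and $F$ are piecewise $C^s$, with $s>0$ not an integer, then so is $\nabla f$ in $B_{R/2}$, with the corresponding estimate.
\end{proposition}

\subsection{The abstract Cauchy--Kovalevskaya theorem}
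The following is due to Nishida \cite{Ni}.

\begin{proposition}\label{CK}
Let $(\mathcal B_s)_{0<s\le s_0}$ be Banach spaces with $\mathcal B_s\subset\mathcal B_{s'}$ and $\|\cdot\|_{s'}\le\|\cdot\|_s$ for $s'<s$. Suppose that $\Phi$ maps $\{\|f\|_s<\varrho\}$ into $\mathcal B_{s'}$ for all $s'<s$, with
\[
\|\Phi(f)-\Phi(g)\|_{s'}\le\frac{C\|f-g\|_s}{s-s'},\qquad\|\Phi(0)\|_s\le\frac C{s_0-s}.
\]
Then there is $c>0$ such that $f_t=\Phi(f)$, $f(0)=0$, has a unique solution that, for each $s<s_0$, is $C^1$ with values in $\{\|f\|_s<\varrho\}$ for $|t|<c(s_0-s)$.
\end{proposition}

\end{document}
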